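# The fundamental theorem of Poincaré surgery by desuspending the Umkehr map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, manifold-free proof that a normal map of Poincaré spaces with vanishing surgery obstruction is normally cobordant to a homotopy equivalence. One argument covers all fundamental groups and all dimensions $d\ge 3$, even or odd. The cobordism is obtained by attaching cells to the source. Its second end is a desuspension of the Umkehr map.

## 1. Introduction

Poincaré spaces are homotopy finite and satisfy duality with all local coefficients. Let $X$ be a connected Poincaré space of dimension $d$, with fundamental group $\pi$, orientation character $w$ and Spivak fibration $\xi$. For a space $A$ over $X$, write $A^\xi$ for the Thom spectrum of the pullback of $\xi$.

A *normal map* $(f,b)\colon M\to X$ is a degree one map of Poincaré spaces together with an equivalence $b\colon \xi_M\simeq f^*\xi$. We use $b$ to regard the normal invariant of $M$ as a class $\alpha_M\in\pi_d(M^\xi)$. Since $f$ has degree one, $\alpha:=f_*\alpha_M$ is a normal invariant for $X$. The surgery obstruction $\sigma(f,b)\in L^h_d(\pi,w)$ is recalled in §2.3.

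**Theorem.** *Let $d\ge3$. If $\sigma(f,b)=0$, then $(f,b)$ is normally cobordant to a homotopy equivalence. More precisely, there exist*

- *a Poincaré pair $(W,M\sqcup X)$ of dimension $d+1$;*
- *a map $W\to X$ restricting to $f$ on $M$ and to the identity on $X$;*
- *a class $\alpha_W\in\pi_{d+1}(W^\xi,(M\sqcup X)^\xi)$ with boundary $\alpha-\alpha_M$, whose Hurewicz image is the fundamental class.*

A function $W\to[0,1]$ equal to $0$ on $M$ and $1$ on $X$ turns these data into a normal cobordism over $X\times[0,1]$.

**Previous results.** Quinn announced the high-dimensional theorem in 1972 [Q1], but his argument rested on a false lemma (see [K2, §1.3]). The treatments of Jones [J], Hodgson [Ho] and Hausmann–Vogel [HV, Thm. 5.1] make essential use of manifolds. Klein gave manifold-free proofs, first for trivial $\pi$ and $d=5$ or $d\ge7$ [K2], and then for all $\pi$ and $d\ge8$ [K4, Thm. A]. The latter proof performs surgeries using Poincaré embedding and immersion theorems, including those of [K3]. It treats even dimensions by forms, and odd dimensions by Heegaard splittings and formations.

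**What is new.** The theorem above contains [K4, Thm. A] and lowers its bound from $8$ to $3$. The main contribution is the proof. It uses no manifolds, no Poincaré embeddings or immersions, and no distinction of parity. No geometric surgery is performed, even below the middle dimension. We do not reprove Theorems B–D of [K4].

The idea is as follows. The hard part of a Poincaré surgery is to find the other end of its trace. We build the whole cobordism $W$ at once, so the other end is known in advance to be $X$, and only a map $X\to W$ is missing. The Umkehr map provides one stably. The obstruction to desuspending it is the image in $W$ of the quadratic structure on the surgery kernel. An algebraic null-cobordism supplies a null-homology of exactly this class.

**Credit.** The algebraic framework is Ranicki's [R1, R2]. The view of his quadratic construction as a desuspension obstruction is developed by Crabb and Ranicki [CR]. Finding sections from fibrewise stable data is in the spirit of Klein and Williams [KW]. The plan of realizing a highly connected algebraic null-cobordism geometrically appears in Quinn's sketch [Q2, §3], which he labels a "conjecture with hints" and which anticipates the range $d\geq 3$. That sketch removes cells by a generalized Whitney trick. Here cells are only attached.

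## 2. Standard facts

Put $\Lambda=\mathbb Z[\pi]$, with the $w$-twisted involution. Write $C$ and $\bar C$ for singular and reduced singular chains. For a space $A$ over $X$, let $\tilde A$ be the pullback of the universal cover, and put
$$H^w_q(A)=H_q(\mathbb Z^w\otimes_\Lambda C(\tilde A)).$$
Cohomology has coefficients in $\Lambda$ unless others are shown. Any map is regarded as a pair by means of its mapping cylinder. Maps to $X$ are replaced by fibrations whenever we refer to their fibres.

A chain complex is *$n$-connective* if $H_q=0$ for $q<n$. A map is *$n$-connected* if it is bijective on homotopy groups in degrees $<n$ and onto in degree $n$; for chain maps we use homology groups. A $\Lambda$-complex is *finite* if it is equivalent to a bounded complex of finitely generated free modules.

### 2.1. The quadratic construction

For a chain complex $N$, put $D_2N=(N\otimes_{\mathbb Z}N)_{h\Sigma_2}$. For a map $j\colon K\to N$ of free $\Lambda$-complexes, Ranicki's groups are
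$$Q_n(N)=H_n(\mathbb Z^w\otimes_\Lambda D_2N),\qquad Q_n(j)=H_n(\mathbb Z^w\otimes_\Lambda\operatorname{cone}D_2j).$$
Slant product with the transfer $(1+T)\delta$ of a class $\delta\in Q_n(j)$ gives its *duality map*
$$\delta^\sharp\colon H^q(N)\to H_{n-q}(\operatorname{cone}j).$$

Let $Q=\Omega^\infty\Sigma^\infty$. A *stable map* $g$ from $B$ to $A$ is a map $B\to Q(A_+)$. It induces $g_*\colon C(B)\to C(A)$.

The *quadratic construction* is a chain map $\psi\colon\bar C(QF)\to D_2\bar C(F)$, natural in the based space $F$. Taking $F=A_+$ and composing with $g$ gives $\psi_g\colon C(B)\to D_2C(A)$. Naturality is homotopy coherent, so the construction applies to $\pi$-spaces and to pairs. We use three properties ([R2, §§1, 6], [CR]).

**(Q1)** If $g$ is an ordinary map, then $\psi_g$ is naturally null-homotopic.

**(Q2)** There is a natural homotopy $(1+T)\psi_g\simeq(g_*\otimes g_*)\Delta-\Delta g_*$, up to a sign convention that plays no role. Thus, for a stable $\pi$-map of pairs $g\colon(\tilde B,\tilde B')\to(\tilde A,\tilde A')$ and $z\in H^w_n(B,B')$,
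$$(\psi_gz)^\sharp(a)=g_*(g^*a\cap z)-a\cap g_*z\qquad(a\in H^q(A)).$$

**(Q3)** If $F$ is $(m-1)$-connected with $m\ge2$, then $\psi$ induces an isomorphism
$$H_q(QF,F)=H_q(QF)/H_q(F)\longrightarrow H_q(D_2\bar C(F))\qquad(q<3m).$$

Property (Q3) expresses the classical splitting $\bar C(QF)\simeq\bigoplus_{k\ge1}(\bar C(F)^{\otimes k})_{h\Sigma_k}$ [BE, S]. The $k$-th summand is $km$-connective, and $\psi$ is an equivalence on the second.

(The last assertion also follows from (Q2). On the second summand, $\psi$ is an endomorphism of a homogeneous quadratic functor, so it suffices to check the second cross-effect [G]. There $\psi$ is multiplication by an integer. Applying (Q2) to the Pontryagin product of the two generators of $H_m(Q(S^m\vee S^m))$ shows that this integer is $\pm1$.)

### 2.2. The Umkehr map

A *stable section* of $A\to X$ is a section of the fibration with fibres $Q((A_x)_+)$. It induces both a stable $\pi$-map $\tilde X\to\tilde A$ and a map $X^\xi\to A^\xi$. Poincaré duality with coefficients in a parametrized spectrum [K1] says that
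$$\{\text{stable sections of }A\}/\text{homotopy}\longrightarrow\pi_d(A^\xi),\qquad v\mapsto v_*\alpha,$$
is a bijection. (It follows from ordinary duality by induction up the fibrewise Postnikov tower.)

Let $v$ be the stable section of $M\to X$ with $v_*\alpha=\alpha_M$. Then $v_*[X]=[M]$. Also $fv\simeq1$ as stable sections, because $f_*\alpha_M=\alpha$.

The induced stable $\pi$-map $\tilde X\to\tilde M$ is the *Umkehr map* of [R2, §4], that is, the equivariant $S$-dual of $\tilde M^\xi\to\tilde X^\xi$. Indeed, that dual is characterized by the equation
$$(v\wedge1)\Delta\alpha=(1\wedge f)\Delta\alpha_M\quad\text{in }\pi_d(\tilde M_+\wedge_\pi\tilde X^\xi),$$
which holds because $v$ is fibrewise and $v_*\alpha=\alpha_M$.

### 2.3. The surgery obstruction

For a factorization $M\xrightarrow{i}V\xrightarrow{p}X$ of $f$, define the *kernel*
$$K_V=\operatorname{cone}\big(i_*v_*\colon C(\tilde X)\to C(\tilde V)\big),$$
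with its canonical map $e\colon C(\tilde V)\to K_V$. Since $p_*i_*v_*\simeq1$, we have $C(\tilde V)\simeq K_V\oplus C(\tilde X)$. Moreover,
$$H_q(K_V)\cong H_{q+1}(\tilde X,\tilde V),\qquad\operatorname{cone}(K_M\to K_V)\simeq C(\tilde V,\tilde M).$$

The *quadratic structure* on $K_M$ is
$$\theta=(D_2e)\,\psi_v[X]\in Q_d(K_M).$$
The surgery obstruction $\sigma(f,b)$ is the cobordism class of the quadratic Poincaré complex $(K_M,\theta)$ [R2]. This is the obstruction used in [K2, §6]; in [K4, §10 and App. B] it is represented by a form or a formation.

Thus $\sigma(f,b)=0$ means that $(K_M,\theta)$ has a *null-cobordism*. This is a map $j\colon K_M\to N$ to a finite complex, together with a class $\delta\in Q_{d+1}(j)$ such that $\partial\delta=\theta$ and $\delta^\sharp$ is an isomorphism.

We need two formal facts about such complexes ([R1, Props. 3.4, 4.1]; see [R3, §1] for arbitrary bounded complexes).

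**(A1)** If $(j,\delta)$ is a null-cobordism, then $B=\operatorname{cone}j$ carries a class $\chi\in Q_{d+1}(B)$ whose algebraic boundary is equivalent to $(K_M,\theta)$. Conversely, any finite $(B,\chi)$ with this boundary gives a null-cobordism with $N=B^{d+1-*}$.

**(A2)** If a map $B\to R$ of finite complexes sends $\chi$ to zero, then algebraic surgery gives $(B',\chi')$ with equivalent boundary. Here $B'$ is the cone of a map $R^{d+1-*}\to\operatorname{fibre}(B\to R)$.

## 3. Proof of the theorem

Assume $\sigma(f,b)=0$ and put $m=\lceil d/2\rceil$. Since $d\geq3$,
$$m\ge2,\qquad d\le2m\le d+1,\qquad m+1\le d.$$

### Step 1. The space $W$

**Lemma 1.** *There is a factorization $M\xrightarrow{i}W\xrightarrow{p}X$ of $f$ such that*

1. *$W$ is obtained from $M$ by attaching finitely many cells of dimension $\le m+1$;*
2. *$p$ is $m$-connected;*
3. *the map $j\colon K_M\to K_W$ underlies a null-cobordism $(j,\delta)$.*

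*Proof.* We first improve the algebraic null-cobordism. Take $(B,\chi)$ as in (A1), with $B$ bounded, finitely generated and free. Let $R$ be the quotient of $B$ by its subcomplex in degrees $\le d+1-m$. Then $Q_{d+1}(R)=0$, because $2(d+2-m)>d+1$. So (A2) applies, and gives a complex $B'$ with a finite free model in degrees $\le\max(d+1-m,m)=d+1-m$. By (A1) there is a null-cobordism $j_0\colon K_M\to N$ with $N$ finite, free and concentrated in degrees $\ge m$.

We now realize $N$. Take $f$ to be a cellular map of finite complexes. Let $V$ be the union of $M$ and the $m$-skeleton of the mapping cylinder of $f$. Then $V\to X$ is $m$-connected. Hence $\pi_1V=\pi$, the complex $K_V$ is $m$-connective, and $H_m(K_V)\cong\pi_{m+1}(X,V)$ by the Hurewicz theorem.

The map $j_0$ extends to $K_V\to N$, since the obstruction groups $H^q(V,M;H_{q-1}N)$ all vanish. Wedging an $m$-sphere onto $V$, mapped to a point of $X$, adds to $K_V$ a free summand in degree $m$. We may send its generator to any element of $H_m(N)$. As $H_m(N)$ is finitely generated, we can therefore make $H_m(K_V)\to H_m(N)$ onto.

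Now $P=\operatorname{cone}(K_V\to N)$ is $(m+1)$-connective. It is also the cone of a map
$$C(\tilde V,\tilde M)\to\operatorname{cone}j_0\simeq N^{d+1-*},$$
so it has a finite free model in degrees $\le m+1$. Hence its only homology module is $H_{m+1}(P)$, which is finitely generated and stably free. Wedge on further $m$-spheres, sent to zero in $N$, to make this module free.

Attach $(m+1)$-cells to $V$, over $X$, along the images of a basis under
$$H_{m+1}(P)\to H_m(K_V)\cong\pi_{m+1}(X,V).$$
The resulting space $W$ satisfies (1) and (2). There are equivalences $K_W\simeq\operatorname{cone}(\Sigma^{-1}P\to K_V)\simeq N$ under $K_M$, which gives (3). ∎

Since $m+1\le d$ and $H^w_{d+1}(M)=0$, we have
$$H^w_{d+1}(W,M)=0,\qquad H^w_{d+1}(W)=0.\tag{1}$$

### Step 2. A stable second end

For a space $F$, let $F^{\rm st}$ be the homotopy fibre of $Q(F_+)\to QS^0$ over the identity. There is a natural map $F\to F^{\rm st}$. If $F$ is based, then $Q(F_+)\simeq QF\times QS^0$, so the composite $F^{\rm st}\to Q(F_+)\to QF$ is an equivalence under $F$.

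Apply this functor to the fibres of $p\colon W\to X$, obtaining a fibration $Y\to X$ with $W\subset Y$. It comes with two maps:

- a fibrewise stable map $r$ from $Y$ to $W$ that is the identity on $W$, given by $F^{\rm st}\to Q(F_+)$;
- an ordinary section $u\colon X\to Y$ with $ru=iv$, given by $iv$ and the homotopy $fv\simeq1$.

The fibre $F$ of $p$ is $(m-1)$-connected. So $\tilde W$ and $\tilde Y$ are simply connected, and $(Y,W)$ is $(2m-1)$-connected by Freudenthal's theorem. Put
$$\Psi=(D_2e)\,\psi_r\colon C(\tilde Y)\to D_2K_W.$$

**Lemma 2.** *The map $(r_*,\Psi)\colon H^w_q(Y)\to H^w_q(W)\oplus Q_q(K_W)$ is injective for $q=d$ and surjective for $q=d+1$.*

*Proof.* Since $d\le2m$, it suffices to show that $(r_*,\Psi)\colon C(\tilde Y)\to C(\tilde W)\oplus D_2K_W$ is $(2m+1)$-connected. For this we may forget the action of $\pi$.

The map $r$ is a retraction, and $\Psi$ vanishes on $H_*(\tilde W)$ by (Q1). So we must show that the bottom arrow below is bijective for $q\le2m$ and onto for $q=2m+1$:
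$$\begin{array}{ccc}
H_q(QF,F)&\xrightarrow{\ \psi\ }&H_q(D_2\bar C(F))\\
\downarrow&&\downarrow\\
H_q(\tilde Y,\tilde W)&\xrightarrow{\ \Psi\ }&H_q(D_2K_W).
\end{array}$$
The vertical maps come from including a fibre. On the right we use that $C(F)\to K_W$ factors up to homotopy through $\bar C(F)$, since $H_0(K_W)=0$. The square commutes by naturality of $\psi$.

Consider the Serre spectral sequences
$$H_a(\tilde X;H_b(QF,F))\Rightarrow H_{a+b}(\tilde Y,\tilde W),\qquad H_a(\tilde X;\bar H_b(F))\Rightarrow H_{a+b}(K_W).$$
Since $\tilde X$ is simply connected, the first shows that the left arrow is bijective for $q\le2m$. The second shows that $\bar C(F)\to K_W$ is $(m+1)$-connected. Both of these complexes are $m$-connective, so the induced map of tensor squares is $(2m+1)$-connected. The same then holds for $D_2$. Thus the right arrow is bijective for $q\le2m$ and onto for $q=2m+1$.

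Finally, the top arrow is bijective for $q\le2m+1$ by (Q3), because $2m+1<3m$. ∎

Let $E=M\sqcup X$, and form the pair $(Y,E)$ using $(i,u)\colon E\to Y$. Since $ru=iv$, the map $r$ is a stable map of pairs $(Y,E)\to(W,M)$, given on $E$ by $(1,v)$. Its quadratic construction, followed by $e$, gives a map $\Psi$ of exact sequences:
$$\begin{array}{ccccccc}
H^w_{d+1}(Y)&\to&H^w_{d+1}(Y,E)&\xrightarrow{\partial}&H^w_d(E)&\to&H^w_d(Y)\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
Q_{d+1}(K_W)&\to&Q_{d+1}(j)&\xrightarrow{\partial}&Q_d(K_M)&\to&Q_d(K_W).
\end{array}$$

By (Q1) and the definition of $\theta$, the class $[X]-[M]\in H^w_d(E)$ maps down to $\theta=\partial\delta$. Its image in $H^w_d(Y)$ is therefore killed by $\Psi$. That image is also killed by $r_*$, because $v_*[X]=[M]$. By Lemma 2 it is zero.

So $[X]-[M]=\partial z$ for some $z$, and $\Psi z-\delta$ comes from $Q_{d+1}(K_W)$. By Lemma 2 again, we can correct $z$ by an element of $H^w_{d+1}(Y)$ to obtain
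$$z\in H^w_{d+1}(Y,E),\qquad\partial z=[X]-[M],\qquad\Psi z=\delta.\tag{2}$$

### Step 3. Desuspension

A homotopy $h\colon I\times X\to Y$ from a map $s\colon X\to W$ to $u$ defines a map of pairs $\kappa\colon(W,E)\to(Y,E)$. Here $(W,E)$ is formed using $(i,s)\colon E\to W$.

**Lemma 3.** *There exist $s$ and $h$ such that $z=\kappa_*[W]$ for some class $[W]\in H^w_{d+1}(W,E)$.*

*Proof.* The pair $(Y,W)$ is $(d-1)$-connected, so $G=C(\tilde Y,\tilde W)$ is $d$-connective. Choose fundamental cycles $x$ of $X$ and $x_M$ of $M$. Then $z$ is represented by $x-x_M$ together with a twisted chain $c$ of $Y$ satisfying $\partial c=u_*x-i_*x_M$.

It suffices to find $s$ and $h$ such that
$$c-h_*(I\times x)\ \text{ is a boundary in }\mathbb Z^w\otimes_\Lambda G.\tag{3}$$
Indeed, then $c=h_*(I\times x)+c'$ modulo boundaries, with $c'$ a chain of $W$. This chain satisfies $\partial c'=s_*x-i_*x_M$ and represents the required class $[W]$.

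*First we find a chain homotopy.* Evaluation on $x$ is the composite
$$\operatorname{Hom}_\Lambda(C(\tilde X),G)\xrightarrow{\ \cap x\ }\mathbb Z^w\otimes_\Lambda(C(\tilde X)\otimes G)\longrightarrow\mathbb Z^w\otimes_\Lambda G,$$
which raises degrees by $d$. The first map is an equivalence by Poincaré duality. The second is induced by the augmentation $C(\tilde X)\to\mathbb Z$. It is $(d+2)$-connected, because $\tilde X$ is simply connected and $G$ is $d$-connective. Hence evaluation is bijective on $H_0$ and $H_1$ of the Hom complex.

The chain map $u_*\colon C(\tilde X)\to G$ evaluates to the boundary $\partial c$. By injectivity on $H_0$, there is a chain homotopy $\beta$ from $0$ to $u_*$. Then $c-\beta(x)$ is a cycle. By surjectivity on $H_1$, we can alter $\beta$ so that $c-\beta(x)$ is a boundary.

*Now we realize $\beta$.* Pass to singular simplicial sets. Let $A=\mathbb Z[\tilde Y]/\mathbb Z[\tilde W]$ be the simplicial $\Lambda$-module corresponding to $G$. Let $\gamma\colon\tilde Y\to A$ be the canonical map, and let $Z$ be its homotopy fibre over $0$. By the Dold–Kan correspondence, $\beta$ comes from an equivariant homotopy from $0$ to $\gamma\tilde u$. This is an equivariant lift $\tilde X\to Z$ of $\tilde u$.

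Since $\gamma(\tilde W)=0$, there is also an equivariant map $\tilde W\to Z$. The induced map
$$\pi_q(\tilde Y,\tilde W)\to\pi_q(\tilde Y,Z)=\pi_q(A)=H_q(\tilde Y,\tilde W)$$
is the Hurewicz map. The pair $(\tilde Y,\tilde W)$ is $(d-1)$-connected and $\tilde W$ is simply connected, so this map is bijective for $q\le d$ and onto for $q=d+1$. (Combine [Ha, Prop. 4.28] with the Hurewicz theorem for $\tilde Y/\tilde W$.) By the exact sequence of the triple, $\pi_q(Z,\tilde W)=0$ for $q\le d$.

The obstructions to deforming $\tilde X\to Z$ equivariantly into $\tilde W$ lie in $H^q(X;\pi_q(Z,\tilde W))$. These groups vanish for $q\le d$ by what we just proved, and for $q>d$ by duality. So a deformation exists. It consists of a homotopy $h$ from a map $s\colon X\to W$ to $u$, together with an equivariant homotopy, relative to the ends, between $\gamma\tilde h$ and $\beta$. Thus $h_*(I\times x)-\beta(x)$ is a boundary, which proves (3). ∎

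### Step 4. The pair $(W,E)$ is the required cobordism

Regard $(W,E)$ as a pair over $X$ by means of $\kappa$ and $Y\to X$. The structure map is $f$ on $M$ and the identity on $X$. The composite
$$g=r\kappa\colon(W,E)\to(W,M)$$
is a fibrewise stable map of pairs. It restricts to the identity of $(W,M)$, and to $v$ on $X$. By (2) and Lemma 3,
$$\partial[W]=[X]-[M],\qquad\delta=(D_2e)\,\psi_g[W].$$

*Duality.* By (1), $g_*[W]=0$. Also $g^*$ is the identity on $H^*(W)$. Hence (Q2) gives
$$\delta^\sharp(a)=g_*(e^*a\cap[W])\qquad(a\in H^q(K_W)).\tag{4}$$
Consider the diagram
$$\begin{array}{ccccccccc}
0&\to&H^q(K_W)&\xrightarrow{e^*}&H^q(W)&\xrightarrow{s^*}&H^q(X)&\to&0\\
&&\downarrow&&\downarrow{\scriptstyle\cap[W]}&&\downarrow{\scriptstyle\cap[X]}\\
0&\to&H_{d+1-q}(\tilde W,\tilde M)&\to&H_{d+1-q}(\tilde W,\tilde E)&\xrightarrow{\partial}&H_{d-q}(\tilde X)&\to&0.
\end{array}$$
The top row is exact because $s_*\simeq r_*u_*=i_*v_*$ is split injective up to homotopy, with cone $K_W$. The bottom row is the sequence of the triple $(W,E,M)$. It is short exact because $g_*$ is a left inverse of its first map.

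The right square commutes up to sign, since $\partial[W]=[X]-[M]$. It therefore induces the left vertical map, and (4) identifies that map with the isomorphism $\delta^\sharp$. By the five lemma, $\cap[W]$ is an isomorphism.

The complexes involved are finite and $\pi_1W=\pi$. So $\cap[W]$ is a chain equivalence, and duality holds with all local coefficients. As $M$ and $X$ are Poincaré spaces, $(W,E)$ is a Poincaré pair with fundamental class $[W]$.

*Normal data.* The map $g$ induces the identity of $W^\xi$. It sends $\alpha-\alpha_M\in\pi_d(E^\xi)$ to $v_*\alpha-\alpha_M=0$ in $\pi_d(M^\xi)$. Hence $\alpha-\alpha_M$ vanishes in $\pi_d(W^\xi)$, and so it is the boundary of a class $\alpha_W\in\pi_{d+1}(W^\xi,E^\xi)$.

The Hurewicz image of $\alpha_W$ in $H^w_{d+1}(W,E)$ has the same boundary as $[W]$. Since $H^w_{d+1}(W)=0$ by (1), it equals $[W]$. Thus the pullback of $\xi$ is the Spivak fibration of $(W,E)$, with normal invariant $\alpha_W$. This proves the theorem. ∎
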